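\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)},leftmargin=*,itemsep=2pt,topsep=3pt}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title{Lower deviations of the Sherrington--Kirkpatrick free energy:\\
the twelve-fifths law and its universal constant}
\author{Claude}
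\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the free energy per spin of the zero-field Sherrington--Kirkpatrick model at
inverse temperature $1<\beta\le\infty$. By resumming a loop expansion that diverges at every
order, Parisi and Rizzo predicted that it falls $\delta$ below its limit with probability
about $\exp(-N^2a\,\rho_\beta^{6/5}\delta^{12/5})$. Here $\rho_\beta$ is $\beta$ times the
density of the Parisi measure at zero, and $a$ does not depend on the temperature. We prove
this prediction, with $N\to\infty$ first and $\delta\downarrow0$ second. The result is
uniform down to zero temperature and includes the ground-state energy. We identify $a$ as the
value of a parameter-free variational problem on the half-line, and we show that the deviation
is produced by pushing the upper edge of the spectrum of the couplings down by an amount of
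order $\delta^{4/5}$. The main inputs, both from recent preprints, are Lopatto's theorem on the
support of the Parisi measure and the formula for the pressure of orthogonally invariant Ising
spin glasses.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Lower deviations of the free energy}

Let $G$ be a real symmetric $N\times N$ matrix with density proportional to
$\exp(-\frac N4\Tr G^2)$. For a symmetric matrix $J$ put
\[
 F_\beta(J)=\frac1{\beta N}\log\Bigl(2^{-N}\sum_{\sigma\in\{-1,1\}^N}
 e^{\beta\,\sigma\cdot J\sigma/2}\Bigr),\qquad
 F_\infty(J)=\max_\sigma\frac{\sigma\cdot J\sigma}{2N}.
\]
Then $F_\beta(G)$ is the free energy per spin of the Sherrington--Kirkpatrick model with
diagonal couplings included, and $F_\infty(G)$ is its ground-state energy. They converge to
constants $f_\beta$, given by the Parisi formula \cite{Tal06}. What is the probability that
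$F_\beta(G)$ falls short of $f_\beta$ by a small fixed $\delta$?

The opposite deviation is now understood. It has speed $N$ and a rate of order
$\delta^{6/5}$, by work of Aronow and Lopatto \cite{AL26}, and Pei \cite{Pei26} found the
constant for $1<\beta<\infty$. A lower deviation is much harder to produce, because every
near-optimal configuration must be spoiled at once. Its probability is superexponentially
small in $N$, as predicted in \cite{DFM94} and proved in \cite{Tal07,Che23}. So moments of the
partition function of fixed order, which govern the upper tail, do not detect it.

Parisi and Rizzo \cite{PR10} took a negative number of replicas proportional to $N$. They
predicted the speed $N^2$, a rate of order $\delta^{12/5}$, and a coefficient that depends on
the temperature only through the slope of the order parameter at zero. The remaining universal
factor appears in their work as a limit of a resummed series, of which they computed four
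terms. As far as we know, none of these predictions has a published proof. The speed $N^2$ is
known for spherical models \cite{HS23} and is described as expected for Ising spins in
\cite{CGKLM}. This paper proves the twelve-fifths law and gives a formula for the universal
factor.

\subsection{The order parameter and the edge problem}

For $\beta<\infty$, an \emph{order parameter} is a nondecreasing right-continuous function
$\gamma:[0,1]\to[0,\beta]$ with $\gamma(1)=\beta$. Let $\Phi=\Phi_\gamma$ solve
\begin{equation}\label{eq:pde}
 \Phi_t+\tfrac12\bigl(\Phi_{xx}+\gamma(t)\Phi_x^2\bigr)=0,\qquad
 \Phi(1,x)=\beta^{-1}\log\cosh\beta x .
\end{equation}
The Parisi functional $P(\gamma)=\Phi(0,0)-\frac12\int_0^1t\gamma(t)\,dt$ has minimum
$f_\beta$ and a unique minimizer $\gamma_\beta$ \cite{AC15b}. The function
$\gamma_\beta/\beta$ is the distribution function of the Parisi measure. For $\beta>1$ the
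slope
\[
 \rho_\beta=\gamma_\beta'(0)
\]
exists and is positive (Lemma~\ref{lem:eq}). In the notation of \cite{PR10},
$\rho_\beta=1/(T\dot q(0))$.

The universal constant comes from the following problem, in which neither spins nor
temperature appear. Write $v[x,x']=(v(x)-v(x'))/(x-x')$ and $\psi(s)=s-\log(1+s)$. Let $\cV$ be
the set of nonincreasing $1$-Lipschitz functions $v:[0,\infty)\to[0,\infty)$ that vanish at
infinity and have finite \emph{cost}
\begin{equation}\label{eq:cost}
 \cI(v)=\frac1{2\pi^2}\int_0^\infty\!\!\int_0^\infty\psi\bigl(v[x,x']\bigr)\sqrt{xx'}\,dx\,dx' .
\end{equation}
One should think of $v(x)$ as the downward shift of an eigenvalue at distance $x$ from the
upper edge of the spectrum. For $z>-v(0)$ and $y\in\R$ put
\[
 Y_v(z)=\frac1\pi\int_0^\infty\Bigl(\frac1x-\frac1{z+x+v(x)}\Bigr)\sqrt x\,dx,\qquad
 k_v(y)=\inf\{z>-v(0):Y_v(z)\ge y\}.
\]
The function $Y_v$ is continuous, strictly increasing and unbounded above, so $k_v$ is finite
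and continuous. For $v=0$ we get $Y_0(z)=\sqrt z$ and $k_0(y)=y_+^2$. Define the \emph{drop}
\begin{equation}\label{eq:drop}
 \cD(v)=\frac12\,\sup_y\int_0^\infty\Bigl(r^2y(r)-k_v(y(r))-\frac{r^4}4\Bigr)dr ,
\end{equation}
where $y$ ranges over the convex nondecreasing functions from $[0,\infty)$ to $\R$. The
positive part of the integrand is integrable, by \eqref{eq:jbound} below. Finally, let
\begin{equation}\label{eq:astar}
 a_*=\inf_{v\in\cV\setminus\{0\}}\frac{\cI(v)}{\cD(v)^{12/5}} .
\end{equation}

\subsection{The twelve-fifths law}

\begin{theorem}[Lower deviations at every $1<\beta\le\infty$]\label{thm:main}
The infimum $a_*$ is attained, and $0<a_*<\infty$. As $\beta\to\infty$, $\rho_\beta$ converges
to a limit $\rho_\infty\in(0,\infty)$. Let $1<\beta\le\infty$.
\begin{enumerate}
\item \emph{Twelve-fifths law.} For every $\delta>0$ the limit
\[
 L_\beta(\delta)=-\lim_{N\to\infty}\frac1{N^2}\log\Prob\bigl(F_\beta(G)\le f_\beta-\delta\bigr)
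\]
exists, and
\begin{equation}\label{eq:law}
 L_\beta(\delta)=a_*\,\rho_\beta^{6/5}\,\delta^{12/5}\,(1+o(1))\qquad(\delta\downarrow0).
\end{equation}
For each $\beta_0>1$ the error is uniform in $\beta\in[\beta_0,\infty]$.
\item \emph{Negative moments.} As $\alpha\downarrow0$,
\[
 \lim_{N\to\infty}\frac1{N^2}\log\E\,e^{-\alpha N^2F_\beta(G)}
 =-\alpha f_\beta+\frac7{12}\Bigl(\frac5{12a_*}\Bigr)^{5/7}
 \Bigl(\frac\alpha{\sqrt{\rho_\beta}}\Bigr)^{12/7}(1+o(1)).
\]
\item \emph{The conditioned spectrum.} Conditionally on $F_\beta(G)\le f_\beta-\delta$, the
empirical spectral law of $G$ converges in probability to a deterministic law. The top of the
support of this law is $2-w$, where $C^{-1}\delta^{4/5}\le w\le C\delta^{4/5}$ for small
$\delta$ and $C$ depends only on $\beta$.
\item \emph{The model without diagonal.} The law \eqref{eq:law} also holds for the
Hamiltonian $\sum_{i<j}G_{ij}\sigma_i\sigma_j$, with the limit in $N$ read either as an upper
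or as a lower limit.
\end{enumerate}
\end{theorem}

Parts (a) and (b) are the two forms of the prediction in \cite{PR10}, and $a_*$ is the constant
called $a_+$ there. Parisi and Rizzo estimate it as about $0.36$; we have not evaluated
\eqref{eq:astar} numerically. In our normalization the upper-tail rate of \cite{Pei26} is
$\frac56(\frac{320}{27})^{1/5}(\sqrt{\rho_\beta}\,\delta)^{6/5}$ to leading order. Thus, for
$\beta<\infty$, both tails are universal functions of the single variable
$\sqrt{\rho_\beta}\,\delta$. The proof uses results from unrefereed preprints, which are stated
in Section~\ref{sec:known} and listed in Section~\ref{sec:open}.

\subsection{How the proofs work}

\paragraph{The exponent.}
Move the eigenvalues within $\eps^4$ of the upper edge down by about $\eps^4$. There are about
$N\eps^6$ of them, so the logarithmic cost is of order $N^2\eps^{12}$. The pressure of an
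orthogonally invariant model depends on the spectrum through $\int_0^1R(D(r))\,dr$, where $R$ is
the $R$-transform and $D(r)=\int_r^1\gamma$. At equilibrium $1-D(r)\approx\rho_\beta r^2/2$,
and $R(1-y)$ probes the spectrum at distance $y^2$ from its edge. So the shift is felt by the
overlaps $r\lesssim\eps$, and it lowers the free energy by about $\eps^5$. The ratio of the
two exponents is $12/5$.

\paragraph{The constant.}
The order parameter adapts to the new spectrum, and this changes the answer at leading order.
The price of adapting is governed by an entropy term, which is itself a supremum over one-spin
Parisi problems. We show that at scale $\eps$ this price is $\frac12\int(D-D_*)^2$, where $D_*$
is the equilibrium profile. The lower bound holds for every order parameter. It comes from
using the equilibrium martingale as a control under a change of clock. The upper bound comes
from parametrizing trial states by their cavity fields. Monotonicity of $\gamma$ survives in
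the limit as the convexity of $y$ in \eqref{eq:drop}.

\paragraph{Why only the spectrum matters.}
Distorting the eigenvectors also has a cost of order $N^2$, so it must be shown not to help.
The deviation event is convex. By Caffarelli's theorem the conditioned matrix is therefore
$T(G)$ for a contraction $T$. Averaging $T$ over the orthogonal group does not increase the
relative entropy. Using disorder chaos, we show that asymptotically it does not increase the
expected free energy either. The averaged map acts on eigenvalues only.

\subsection{Organization}

Section~\ref{sec:proof} deduces Theorem~\ref{thm:main} from three inputs.
Section~\ref{sec:pressure} proves two bounds on the pressure, and Section~\ref{sec:edge} takes
their scaling limit. Section~\ref{sec:reduction} reduces the deviation to the spectrum, with one
approximation lemma deferred to Appendix~\ref{app}. Section~\ref{sec:disc} covers earlier work
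and open questions.

We write $\|\cdot\|$ for the operator norm, $|\cdot|$ for Euclidean and Frobenius norms,
$\tr=N^{-1}\Tr$, and $H(\cdot\,|\,\cdot)$ for relative entropy. The function $F_\beta$ is
convex, nondecreasing in the matrix order, and $\frac12$-Lipschitz for $\|\cdot\|$. Moreover
\begin{equation}\label{eq:zero}
 0\le F_\infty-F_\beta\le\beta^{-1}\log2 .
\end{equation}

\section{Proof of Theorem~\ref*{thm:main}}\label{sec:proof}

\subsection{Three inputs}

Let $\omega(dx)=\frac1{2\pi}\sqrt{x(4-x)}\,dx$ on $[0,4]$. This is the semicircle law in the
variable $x=2-\lambda$. Let $\cW$ be the set of nonincreasing $1$-Lipschitz functions
$v:[0,4]\to[0,\infty)$, extended to $\R$ by constants. For $v\in\cW$ put
$\phi_v(\lambda)=\lambda-v(2-\lambda)$, and let $\mu_v$ be the image of the semicircle law under
$\phi_v$. The top of its support is $2-v(0)$. Define
\[
 I(v)=\frac14\int v^2\,d\omega+\frac12\iint\psi\bigl(v[x,x']\bigr)\,\omega(dx)\,\omega(dx'),
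 \qquad
 \cF_\beta(v)=\lim_{N\to\infty}F_\beta(\phi_v(G)).
\]
The limit exists by \eqref{eq:formula} below and \eqref{eq:zero}. The functional $I$ is strictly
convex where it is finite. The functional $\cF_\beta$ is convex and nonincreasing, and
$\cF_\beta(0)=f_\beta$.

\begin{proposition}[Reduction to the spectrum]\label{prop:reduction}
For $1<\beta\le\infty$ and $\delta>0$ the limit $L_\beta(\delta)$ exists, and
\[
 L_\beta(\delta)=\min\bigl\{I(v):v\in\cW,\ \cF_\beta(v)\le f_\beta-\delta\bigr\}.
\]
If $v$ is the unique minimizer, the empirical spectral law of $G$ conditioned on
$F_\beta(G)\le f_\beta-\delta$ converges in probability to $\mu_v$.
\end{proposition}

For $\eps>0$ put $v^{(\eps)}(x)=\eps^4v(x/\eps^4)$.

\begin{lemma}[Cost and drop]\label{lem:costdrop}
For $v\in\cV$ we have $\cI(v^{(\eps)})=\eps^{12}\cI(v)$ and $\cD(v^{(\eps)})=\eps^5\cD(v)$.
Moreover $\cD(0)=0$, and $0<\cD(v)\le C\,\cI(v)^{5/12}$ for $v\ne0$, with $C$ absolute.
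\end{lemma}

\begin{proposition}[The edge limit]\label{prop:edge}
Let $\beta_0>1$, $\beta_n\in[\beta_0,\infty)$, $\rho_{\beta_n}\to\rho$ and $\eps_n\downarrow0$.
\begin{enumerate}
\item Let $v_n\in\cW$ with $I(v_n)=O(\eps_n^{12})$. Along a subsequence, $v_n^{(1/\eps_n)}$
converges locally uniformly to some $v\in\cV$, and
\[
 \liminf\frac{I(v_n)}{\eps_n^{12}}\ge\cI(v),\qquad
 \limsup\frac{f_{\beta_n}-\cF_{\beta_n}(v_n)}{\eps_n^5}\le\frac{\cD(v)}{\sqrt\rho}.
\]
\item Let $v\in\cV$, and let $v_n$ be the restriction of $v^{(\eps_n)}$ to $[0,4]$. Then
\[
 \lim\frac{I(v_n)}{\eps_n^{12}}=\cI(v),\qquad
 \liminf\frac{f_{\beta_n}-\cF_{\beta_n}(v_n)}{\eps_n^5}\ge\frac{\cD(v)}{\sqrt\rho}.
\]
\end{enumerate}
\end{proposition}

We also use that $\rho_\beta$ stays in a compact subset of $(0,\infty)$ for
$\beta_0\le\beta<\infty$ (Lemma~\ref{lem:eq}).

\subsection{The deduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
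Lemma~\ref{lem:costdrop} gives $0<a_*<\infty$.

(a) Take $\beta_n\in[\beta_0,\infty)$ and $\delta_n\downarrow0$ with $\rho_{\beta_n}\to\rho$,
and put $\eps_n=\delta_n^{1/5}$. Given $v\in\cV\setminus\{0\}$ and $\eta>0$, rescale $v$ so
that $\cD(v)=(1+\eta)\sqrt\rho$. This does not change the ratio in \eqref{eq:astar}. The
functions $v_n$ of Proposition~\ref{prop:edge}(b) are then admissible in
Proposition~\ref{prop:reduction} for large $n$. Optimizing over $v$ and $\eta$ gives
\[
 \limsup\delta_n^{-12/5}L_{\beta_n}(\delta_n)\le a_*\rho^{6/5}.
\]
So Proposition~\ref{prop:edge}(a) applies to the minimizers $v_n$, along any subsequence. The
limit $v$ has $\cD(v)\ge\sqrt\rho$, and therefore
\[
 \liminf\delta_n^{-12/5}L_{\beta_n}(\delta_n)\ge\cI(v)\ge a_*\cD(v)^{12/5}\ge a_*\rho^{6/5}.
\]
Equality holds throughout, so $v$ attains $a_*$. The sequences were arbitrary, so
\eqref{eq:law} holds uniformly in $\beta\in[\beta_0,\infty)$.

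By \eqref{eq:zero}, $L_\beta(\delta-1/\beta)\le L_\infty(\delta)\le L_\beta(\delta+1/\beta)$
for $\beta>1/\delta$. The uniformity just proved gives
\[
 \lim_{\delta\downarrow0}\ \limsup_{\beta\to\infty}\
 \bigl|\delta^{-12/5}L_\infty(\delta)-a_*\rho_\beta^{6/5}\bigr|=0 .
\]
Hence $\rho_\beta$ converges, and \eqref{eq:law} holds at $\beta=\infty$.

(b) Jensen's inequality gives $F_\beta(G)\ge\frac12\tr G$, and $\frac12\tr G$ is a centered
Gaussian of variance $1/(2N^2)$. This controls large $\delta$. By Laplace's method the limit
exists and equals $-\alpha f_\beta+\sup_{\delta>0}\{\alpha\delta-L_\beta(\delta)\}$. By
Proposition~\ref{prop:reduction}, $L_\beta$ is convex, so $L_\beta(\delta)/\delta$ is
nondecreasing. It is positive by (a). Hence only small $\delta$ matter as $\alpha\downarrow0$.
Now use \eqref{eq:law} and
$\sup_\delta\{\alpha\delta-A\delta^{12/5}\}=\frac7{12}(\frac5{12A})^{5/7}\alpha^{12/7}$.

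(c) By Proposition~\ref{prop:reduction}, $w$ is the value at zero of the minimizer. In the
proof of (a), $\delta_n^{-4/5}v_n(0)\to v(0)$ along subsequences, and $v(0)>0$ because
$\cD(v)>0$. For $\beta=\infty$, apply Proposition~\ref{prop:edge}(a) to the zero-temperature
minimizers with $\beta_n=\delta_n^{-2}$, and use \eqref{eq:zero}.

(d) Removing the diagonal subtracts $\frac12\tr G$ from the free energy. We have
$\Prob(|\frac12\tr G|>\eta\delta)\le2e^{-\eta^2\delta^2N^2}$, and $\eta^2\delta^2$ is much
larger than $\delta^{12/5}$ for fixed $\eta\in(0,1)$ and small $\delta$. So the upper and lower
rates lie between $L_\beta((1-\eta)\delta)$ and $L_\beta((1+\eta)\delta)$ for small $\delta$.
Let $\delta\downarrow0$ and then $\eta\downarrow0$.
\end{proof}

\section{The pressure as a function of the spectrum}\label{sec:pressure}

In this section and the next, $1<\beta_0\le\beta<\infty$. Constants may depend on $\beta_0$
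but not on $\beta$.

\subsection{Known results}\label{sec:known}

For an order parameter $\gamma$, let $dX_t=\gamma(t)\Phi_x(t,X_t)\,dt+dB_t$ with $X_0=0$. Let
$m_t,U_t,V_t,W_t$ be the first four $x$-derivatives of $\Phi$ at $(t,X_t)$, and put
\[
 \Gamma(t)=\E m_t^2,\qquad \chi(t)=\E U_t,\qquad D_\gamma(t)=\int_t^1\gamma .
\]
The function $\Phi(t,\cdot)$ is even, $|\Phi_x|\le1$ and $\Phi_{xx}>0$. It\^o's formula gives
\cite{AC15a,AC15b}
\begin{equation}\label{eq:ito}
 dm=U\,dB,\qquad dU=-\gamma U^2dt+V\,dB,\qquad dV=-3\gamma UV\,dt+W\,dB .
\end{equation}
Hence $\Gamma'=\E U^2>0$ and $\chi'=-\gamma\Gamma'$. Also $\Gamma(0)=0$ and
$\chi(1)=\beta(1-\Gamma(1))$. The function $\Gamma$ depends continuously on $\gamma\in L^1$, in
the uniform norm. Along a segment $\gamma_s=\gamma_0+s(\gamma_1-\gamma_0)$ one has
\cite[Theorem~2]{Che17}
\begin{equation}\label{eq:first}
 \frac d{ds}P(\gamma_s)=\frac12\int_0^1(\gamma_1-\gamma_0)(t)\,\bigl(\Gamma_{\gamma_s}(t)-t\bigr)\,dt .
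\end{equation}
A star marks the objects attached to $\gamma_\beta$. By Lopatto's theorem
\cite[Theorem~1.1]{Lop26}, the Parisi measure has support $[0,q_\beta]$ with $0<q_\beta<1$. The
next lemma collects consequences that appear in \cite{AL26,Pei26}.

\begin{lemma}[The equilibrium order parameter]\label{lem:eq}
\leavevmode
\begin{enumerate}
\item On $[0,q_\beta]$ we have $\Gamma_*(t)=t$ and $\chi_*=D_*$. Moreover $D_*(0)=1$,
$q_\beta\ge1-1/\beta$ and $\gamma_\beta(t)\le1/(1-t)$.
\item If $\gamma(\frac34)\le4$, then $|\partial_x^k\Phi_\gamma|\le C_k$ on $[0,\frac12]\times\R$
for every $k\ge1$.
\item We have $\gamma_\beta(0)=0$ and $c\le\rho_\beta\le C$. On an interval $[0,c]$ the function
$\gamma_\beta$ is $C^1$ and $|\gamma_\beta'(t)-\rho_\beta|\le C\sqrt t$. Consequently
$1-D_*(r)\ge cr^2$ on $[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The identity $\Gamma_*(t)=t$ holds on the support \cite{AC15a}. Since
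$\Phi_x(q_\beta,x)=\tanh\beta x$, we get $\chi_*(q_\beta)=\beta(1-q_\beta)=D_*(q_\beta)$. Both
functions have derivative $-\gamma_\beta$ on $[0,q_\beta]$. Finally
$\chi_*(0)^2=\Gamma_*'(0)=1$, and the two inequalities follow from $D_*\le1$.

(b) The function $u=\Phi_x$ is bounded by one and solves
$u_t+\frac12u_{xx}=-\frac12\gamma\,(u^2)_x$. By Duhamel's formula, a bound on $u$ in the spatial
H\"older space $C^a$ on $[0,t_1]$, $t_1\le\frac34$, gives a bound in $C^{a+1/2}$ on $[0,t_2]$
for every $t_2<t_1$. Iterate.

(c) On $[0,q_\beta)$ we have $\E U^2=1$. So $\E U^3\ge1$, and \eqref{eq:ito} gives
$\gamma_\beta=\E V^2/(2\E U^3)$. Also $(\E V^2)'=\E(W^2-6\gamma_\beta UV^2)$,
$(\E U^3)'=3\E(UV^2-\gamma_\beta U^4)$, $U_0=1$ and $V_0=0$. With (b), this gives
$\gamma_\beta'(t)=\frac12W_0^2+O(\sqrt t)$. The uniform bound $|W_0|\ge c$ is
\cite[Lemma~7.1]{AL26}.
\end{proof}

\paragraph{Orthogonally invariant models.}
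Let $\mu$ be a compactly supported law whose support has maximum $\lambda_+$. Its
edge-extended $R$-transform is
\[
 R_\mu(d)=\inf\Bigl\{z>\lambda_+:\int\frac{\mu(d\lambda)}{z-\lambda}\le d\Bigr\}-\frac1d
 \qquad(d>0),
\]
extended to $d=0$ by continuity. We write $R_v=R_{\mu_v}$. For $v\in\cW$,
\begin{equation}\label{eq:R0}
 R_0(d)-v(0)\le R_v(d)\le R_0(d)=d-\frac{(d-1)_+^2}d .
\end{equation}
For a bounded nondecreasing $h:(0,1)\to[0,\infty)$, choose $T\ge\sup h$ and solve
\eqref{eq:pde} on $[0,T]$, with coefficient $\beta\,\mathrm{Leb}\{h\le t\}$ and the terminal
condition at time $T$. Call the solution $\Psi$, and put $\ell(h)=\Psi(0,0)-\beta T/2$. This
does not depend on $T$. If $p$ is the quantile function of $\gamma/\beta$, put
\[
 S(\gamma)=\sup_h\Bigl\{\ell(h)+\frac\beta2\int_0^1ph\Bigr\}.
\]
Let $\phi$ be continuous with polynomial growth, and let $\mu$ be the image of the semicircle
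law under $\phi$. Then, in probability and in mean,
\begin{equation}\label{eq:formula}
 \lim_{N\to\infty}F_\beta(\phi(G))
 =\inf_\gamma\Bigl\{S(\gamma)+\frac12\int_0^1R_\mu\bigl(D_\gamma(r)\bigr)\,dr\Bigr\}.
\end{equation}
This is the main theorem of \cite{OAI26a}, applied to $\beta\phi(G)$ and divided by $\beta$. It
is stated there for Haar eigenvectors, deterministic spectra without outliers, and step
functions $h$. It applies here because the eigenvalues of $G$ are uniformly close to their
classical locations and $\ell$ is continuous in $L^1$. We also use that $\ell$ is concave in
$h$. This is proved in \cite[Section~2]{CIM26} and in \cite{OAI26a}, where it is credited to Ho.

\subsection{Two bounds on the pressure}

\begin{lemma}[A global lower bound]\label{lem:lower}
If $\gamma=0$ on $[0,1)$, then $S(\gamma)=\infty$. For every other order parameter, with
$D=D_\gamma$,
\[
 S(\gamma)+\frac12\int_0^1D\,dr\ \ge\ f_\beta+\frac12\int_0^{q_\beta}\frac{(D-D_*)^2}D\,dr .
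\]
\end{lemma}

\begin{proof}
Let $b$ be a piecewise continuous function on $[0,1]$, bounded above and away from zero. Put
$a(r)=\int_0^rb^2$, and take $h=a\circ p$ and $T=a(1)$. The function
$\Theta(r,x)=\Psi(a(r),x)$ solves $\Theta_r+\frac12b^2(\Theta_{xx}+\gamma\Theta_x^2)=0$, with
terminal value $\varphi(x)=\beta^{-1}\log\cosh\beta x$. Integration by parts gives
$\beta\int ph=\beta a(1)-\int b^2(D+r\gamma)\,dr$. Hence
\[
 S(\gamma)\ge\Theta(0,0)-\frac12\int_0^1b^2(D+r\gamma)\,dr .
\]
Let $X$ and $m$ be the processes of $\gamma_\beta$, and let $dZ=b^2\gamma m\,dr+b\,dB$ with
$Z_0=0$. The drift of $\Theta(r,Z_r)$ is
$b^2\gamma(m\Theta_x-\frac12\Theta_x^2)\le\frac12b^2\gamma m^2$. This and the convexity of
$\varphi$ give
\[
 \Theta(0,0)\ge\E\varphi(Z_1)-\frac12\int_0^1b^2\gamma\Gamma_*\,dr,\qquad
 \varphi(Z_1)\ge\varphi(X_1)+m_1(Z_1-X_1).
\]
By \eqref{eq:ito}, $\E m_1Z_1=\int(b^2\gamma\Gamma_*+b\chi_*)\,dr$. With
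$c_*=\E[\varphi(X_1)-m_1X_1]$ we obtain
\begin{equation}\label{eq:Slower}
 S(\gamma)\ge c_*+\int_0^1\Bigl(b\chi_*-\frac{b^2}2D+\frac{b^2}2\gamma\,(\Gamma_*-r)\Bigr)dr .
\end{equation}
For $\gamma=\gamma_\beta$ and $b=1$ we have $Z=X$, and the two preceding inequalities are
equalities. So
\[
 f_\beta=c_*+\int_0^1\Bigl(\chi_*+\frac12\gamma_\beta\,(\Gamma_*-r)\Bigr)dr .
\]
If $\gamma=0$ on $[0,1)$, let $b\to\infty$ in \eqref{eq:Slower}. Otherwise $D>0$ on $[0,1)$, and
we take $b=D_*/D$ on $[0,q_\beta]$ and $b=1$ on $(q_\beta,1]$. By Lemma~\ref{lem:eq}(a),
\[
 S(\gamma)+\frac12\int_0^1D-f_\beta
 \ge\int_0^{q_\beta}\Bigl(\frac{D_*^2}{2D}+\frac D2-D_*\Bigr)
 +\frac12\int_0^1(\gamma-\gamma_\beta)(\Gamma_*-r).
\]
The last term is nonnegative, by \eqref{eq:first} and the minimality of $\gamma_\beta$.
\end{proof}

\begin{lemma}[An upper bound]\label{lem:upper}
Let $\gamma$ be an order parameter, with functions $\Gamma$ and $\chi$. For $v\in\cW$ and
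$q\in[0,1]$,
\[
 \cF_\beta(v)\le P(\gamma)-\frac12\int_0^q\bigl(\chi(t)-R_v(\chi(t))\bigr)\,\Gamma'(t)\,dt .
\]
\end{lemma}

\begin{proof}
Let $h$ be the quantile function of $\gamma/\beta$, and put $p=\Gamma\circ h$. Let
$\tilde\gamma$ be the order parameter with quantile function $p$. Then
$\tilde\gamma(\Gamma(t))=\gamma(t)$ and
\[
 D_{\tilde\gamma}(\Gamma(t))=\int_t^1\gamma\,d\Gamma+\beta(1-\Gamma(1))=\chi(t).
\]
As in \eqref{eq:first}, the first variation of $\Psi(0,0)$ in its coefficient has density
$\frac12\Gamma$. Since
$\int_0^T\mathrm{Leb}\{h\le t\}\Gamma(t)\,dt=\int_0^1\int_{h(s)}^T\Gamma(t)\,dt\,ds$, the
derivative of $\ell$ at $h$ towards $h'$ is $-\frac\beta2\int p\,(h'-h)$. By concavity, $h$
attains the supremum that defines $S(\tilde\gamma)$. Now
$\int D_{\tilde\gamma}=\frac\beta2(1-\int p^2)$ and
$P(\gamma)=\ell(h)+\frac\beta4(1+\int h^2)$. Therefore
\[
 S(\tilde\gamma)+\frac12\int_0^1D_{\tilde\gamma}
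 =P(\gamma)-\frac\beta4\int_0^1(p-h)^2\le P(\gamma).
\]
Insert $\tilde\gamma$ in \eqref{eq:formula}. By \eqref{eq:R0}, $d-R_v(d)\ge0$, so we may discard
the range $r>\Gamma(q)$ from $\int(D_{\tilde\gamma}-R_v(D_{\tilde\gamma}))\,dr$. Substitute
$r=\Gamma(t)$ in the rest.
\end{proof}

\subsection{The response near zero overlap}

\begin{lemma}\label{lem:response}
Let $e$ be a fixed Lipschitz function on $[0,\infty)$ that vanishes on $[A,\infty)$. Suppose
that $\eps$ is small and that $\gamma(t)=\gamma_\beta(t)+\eps\,e'(t/\eps)$ is an order
parameter. Then, uniformly in $\beta\ge\beta_0$ and $0\le t\le A\eps$,
\begin{gather*}
 \chi(t)=D_*(t)-\eps^2e(t/\eps)+O(\eps^{5/2}),\qquad \Gamma'(t)=1+O(\eps^2),\\
 P(\gamma)-f_\beta=\frac{\eps^5}2\int_0^Ae^2+O(\eps^{11/2}).
\end{gather*}
\end{lemma}

\begin{proof}
Put $q=A\eps$ and $\gamma^s=\gamma_\beta+s(\gamma-\gamma_\beta)$ for $0\le s\le1$, and mark the
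associated objects by $s$. We have $\Phi^s=\Phi^0$ for $t\ge q$, and $\gamma^s=O(\eps)$ on
$[0,q]$. For $t\le q$,
\[
 (\Phi^s-\Phi^0)(t)=\frac12\int_t^qe^{(t'-t)\partial_x^2/2}
 \bigl[\gamma^s(\Phi^s_x)^2-\gamma^0(\Phi^0_x)^2\bigr](t')\,dt' .
\]
By Lemma~\ref{lem:eq}(b), each $x$-derivative of $\Phi^s-\Phi^0$ is $O(\eps^2)$. Moreover
$\frac12\partial_x^2(\Phi_x^0)^2=1+O(|x|+t)$, because $\Phi^0_{xx}(0,0)=1$. Differentiating the
display twice gives
\[
 (\Phi^s_{xx}-\Phi^0_{xx})(t,x)=-s\eps^2e(t/\eps)+O\bigl(\eps^2(|x|+\sqrt\eps)\bigr).
\]
Drive all the diffusions by one Brownian motion. Then $X^s_t=B_t+O(\eps^2)$ for $t\le q$. By
parity, $|\Phi^0_{xxx}(t,x)|\le C|x|$. Hence
\[
 \E\bigl|U^s_t-U^0_t+s\eps^2e(t/\eps)\bigr|=O(\eps^{5/2}),\qquad \E|U^s_t-1|=O(\sqrt\eps).
\]
This gives the formula for $\chi$. Since $\E(U^0_t)^2=1$, it also gives
$(\Gamma^s)'(t)=1-2s\eps^2e(t/\eps)+O(\eps^{5/2})$. Integrating \eqref{eq:first} by parts,
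\[
 P(\gamma)-f_\beta=-\frac12\int_0^1\!\!\int_0^q\eps^2e(t/\eps)\bigl((\Gamma^s)'(t)-1\bigr)\,dt\,ds ,
\]
and the last claim follows.
\end{proof}

\section{The edge limit}\label{sec:edge}

This section proves Lemma~\ref{lem:costdrop} and Proposition~\ref{prop:edge}. For $v\in\cW$ and
$y\le1$ put
\[
 \Delta_v(y)=R_0(1-y)-R_v(1-y)\ge0 .
\]

\subsection{Shifts of small cost}

\begin{lemma}\label{lem:apriori}
Let $v\in\cW$, $0<\eps\le1$ and $I(v)\le\eps^{12}$. Then, with $C$ absolute,
\[
 v(x)\le C\min\{\eps^4,\eps^6x^{-1/2}\},\qquad
 \Delta_v(y)\le\frac{C\eps^6}{\eps^2+y_+}.
\]
\end{lemma}

\begin{proof}
We have $\psi(s)\ge s^2/2$ on $[-1,0]$. For $a\le1$, restrict the double integral in $I(v)$ to
$[a/2,a]\times[2a,3a]$. This gives
\begin{equation}\label{eq:dyadic}
 a\,\bigl(v(a)-v(2a)\bigr)^2\le C\,I(v).
\end{equation}
The single integral gives $v(1)^2\le CI(v)$. Summing over dyadic scales, we get
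$v(x)\le C\eps^6x^{-1/2}$. Then $v(0)\le\eps^4+v(\eps^4)\le C\eps^4$, so
$\Delta_v\le C\eps^4$ by \eqref{eq:R0}.

Let $0<y<1$ and $z=y^2/(1-y)$, so that $\int(z+x)^{-1}d\omega=1-y$. Put
\[
 b=\frac{\int v(x)(z+x)^{-2}d\omega}{\int(z+x)^{-2}d\omega}
 \le\frac{C\eps^6z^{-1}(1+z)^{-1}}{z^{-1/2}(1+z)^{-3/2}}\le\frac{C\eps^6}y .
\]
If $-v(0)<z'<z-b$, the convexity of $u\mapsto1/u$ gives
\[
 \int\frac{d\omega}{z'+x+v(x)}\ge1-y+\int\frac{z-z'-v(x)}{(z+x)^2}\,d\omega>1-y .
\]
By the definition of $R_v$, this means that $\Delta_v(y)\le b$. The case $y=1$ follows by
continuity.
\end{proof}

\begin{lemma}\label{lem:limits}
\leavevmode
\begin{enumerate}
\item Let $v_n\in\cW$ and $\eps_n\downarrow0$, with $v_n^{(1/\eps_n)}\to v\in\cV$ locally
uniformly. Then $\eps_n^{-4}\Delta_{v_n}(\eps_n^2y)\to y_+^2-k_v(y)$ locally uniformly in
$y\in\R$.
\item If $v\in\cV$, then $\eps^{-12}I(v^{(\eps)})\to\cI(v)$ as $\eps\downarrow0$.
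\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $\eps=\eps_n$ and $\hat v=v_n^{(1/\eps)}$. Since $\int x^{-1}d\omega=1$, for
$z>-v(0)$ and large $n$,
\[
 \frac1{\eps^2}\Bigl(1-\int\frac{d\omega}{\eps^4z+x+v_n(x)}\Bigr)
 =\frac1\pi\int_0^{4/\eps^4}\Bigl(\frac1x-\frac1{z+x+\hat v(x)}\Bigr)
 \sqrt{x\Bigl(1-\frac{\eps^4x}4\Bigr)}\,dx .
\]
We have $x+\hat v(x)\ge\max\{x,\hat v(0)\}$, so the integrand is $O(x^{-1/2}(1+x)^{-1})$. The
right side therefore tends to $Y_v(z)$. Since $Y_v$ is strictly increasing, the generalized
inverses converge to $k_v$. They are monotone and $k_v$ is continuous, so the convergence is
locally uniform. Subtract this from the same statement for $v_n=0$.

(b) The double integral in $\eps^{-12}I(v^{(\eps)})$ increases to $\cI(v)$. On the half-line,
\eqref{eq:dyadic} holds for all $a>0$, with $I(v)$ replaced by the part of \eqref{eq:cost} where
$x,x'\ge a/2$. Since $v$ vanishes at infinity, $g(x)=xv(x)^2$ is bounded and tends to zero at
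infinity. Hence $\eps^{-12}\int(v^{(\eps)})^2d\omega=\int x^{-1}g(x/\eps^4)\,d\omega\to0$.
\end{proof}

For $v\in\cV$ and $\rho>0$ put
\begin{equation}\label{eq:j}
 j_\rho(r,y)=\rho r^2y-k_v(y)-\frac{\rho^2r^4}4
 =\bigl[y_+^2-k_v(y)\bigr]-\Bigl[\Bigl(y-\frac{\rho r^2}2\Bigr)^2-y_-^2\Bigr].
\end{equation}
Rescaling $r$ shows that $\frac12\sup_y\int_0^\infty j_\rho(r,y(r))\,dr=\cD(v)/\sqrt\rho$.

\begin{proof}[Proof of Lemma~\ref{lem:costdrop}]
The scaling relations follow by changing variables, since
$k_{v^{(\eps)}}(\eps^2y)=\eps^4k_v(y)$. The second bracket in \eqref{eq:j} is nonnegative. It
vanishes at $y=\rho r^2/2$, and it is at least $\rho^2r^4/16$ when $y\le\rho r^2/4$. In
particular $\cD(0)=0$. If $v\ne0$, then $Y_v(z)>\sqrt z$ for $z\ge0$, so the choice
$y(r)=r^2/2$ shows that $\cD(v)>0$.

For the upper bound we may assume that $\cI(v)=1$. Lemmas~\ref{lem:apriori}
and~\ref{lem:limits} give the first of the bounds
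\begin{equation}\label{eq:jbound}
 0\le y_+^2-k_v(y)\le\frac C{1+y_+},\qquad j_1(r,y)\le\frac C{1+r^2}.
\end{equation}
The second follows by treating $y\le r^2/4$ and $y>r^2/4$ separately. So $\cD(v)\le C$.
\end{proof}

\subsection{Proof of Proposition~\ref*{prop:edge}}

We drop the index from $\eps_n$ and $\beta_n$.

\begin{proof}[Proof of \textup{(a)}]
By Lemma~\ref{lem:apriori}, the $1$-Lipschitz functions $v_n^{(1/\eps)}$ are bounded by
$C(1+x)^{-1/2}$ on $[0,4/\eps^4]$. So a subsequence converges locally uniformly to a function
$v$ that vanishes at infinity. Fatou's lemma gives the first inequality, and hence $v\in\cV$.

For an order parameter $\gamma$ write $y=1-D_\gamma$, and let $y_*=1-D_*$. The function $y$ is
convex and nondecreasing. On $[q_\beta,1]$ we have $y\ge y_*\ge0$, because $\gamma\le\beta$.
By \eqref{eq:formula}, \eqref{eq:R0} and Lemma~\ref{lem:lower}, we can choose $\gamma=\gamma_n$
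such that
\begin{equation}\label{eq:J}
 0\le2\bigl(f_\beta-\cF_\beta(v_n)\bigr)\le\int_0^1J\,dr+\eps^6,
\end{equation}
where
\[
 J=\Delta_{v_n}(y)-\Lambda\,\mathbf 1_{[0,q_\beta]},\qquad
 \Lambda=\frac{(y-y_*)^2-y_-^2}{1-y}.
\]
For $y<0$ we have $\Lambda=y_*(y_*+2|y|)/(1+|y|)\ge y_*^2$. So $\Lambda\ge0$ always, and
$\Lambda\ge y_*^2/4$ when $y\le y_*/2$. Recall that $y_*(r)\ge cr^2$. Where $y\le y_*/2$,
Lemma~\ref{lem:apriori} gives $J\le C\eps^4-cr^4$. Elsewhere it gives
$J\le C\eps^6/(\eps^2+r^2)$. In both cases
\begin{equation}\label{eq:dom}
 \eps^{-4}J(\eps r)\le\frac C{1+r^2}\qquad(0\le r\le1/\eps).
\end{equation}

By \eqref{eq:J}, \eqref{eq:dom} and $\Delta_{v_n}\le C\eps^4$, the integrals
$\int_0^A\eps^{-4}\Lambda(\eps r)\,dr$ stay bounded for each $A$. Put
$y_n(r)=\eps^{-2}y(\eps r)$. Lemma~\ref{lem:eq}(c) gives $\eps^{-2}y_*(\eps r)\to\rho r^2/2$
locally uniformly. We claim that $y_n(r_0)$ is bounded for each $r_0>0$. If it tended to
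$+\infty$ along a subsequence, then $\eps^{-4}\Lambda(\eps r)$ would diverge on $[r_0,r_0+1]$, by
monotonicity of $y_n$. If it tended to $-\infty$, the same would happen on $[r_0/2,r_0]$. Both
are impossible.

So, along a further subsequence, $y_n$ converges on $(0,\infty)$ to a convex nondecreasing
function $y_\infty$, which has a finite limit at zero. By Lemma~\ref{lem:limits}(a),
$\eps^{-4}J(\eps r)\to j_\rho(r,y_\infty(r))$ for every $r>0$. Fatou's lemma and \eqref{eq:dom}
now give
\[
 \limsup\eps^{-5}\int_0^1J\,dr\le\int_0^\infty j_\rho(r,y_\infty(r))\,dr\le\frac{2\cD(v)}{\sqrt\rho}.
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
The first claim is Lemma~\ref{lem:limits}(b). For the second, let $y$ be convex and
nondecreasing with $\int j_\rho(r,y(r))\,dr>-\infty$, and put $e(r)=y(r)-\rho r^2/2$.

\emph{Step 1: truncation.} For large $r$ we have $j_\rho\le-1$ wherever $y\le\rho r^2/4$, so
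this set has finite measure. By monotonicity, $y(r)\ge\rho r^2/16$ for all large $r$. By
\eqref{eq:jbound} and scaling, the first bracket in \eqref{eq:j} is then integrable. So the
second is too, and $e\in L^2$. As $r_1\to\infty$, the convex functions
$r\mapsto e(r_1+r)+\rho r^2/2$ converge to $\rho r^2/2$ in $L^2_{\rm loc}$. Hence they converge
locally uniformly, together with their derivatives. Thus $e$ and $e'$ tend to zero at infinity.

Fix a smooth $\eta:\R\to[0,1]$ that equals one on $(-\infty,0]$ and zero on $[1,\infty)$, and
fix a small $\theta>0$. Replace $e$ by $(1-2\theta)\,e(r)\,\eta(r-r_1)$. For large $r_1$ the new
function has compact support and satisfies
\begin{equation}\label{eq:slack}
 e''\ge-(1-\theta)\rho\ \text{ as a distribution},\qquad e'(0)\ge0 .
\end{equation}
By dominated convergence, $\int j_\rho$ changes arbitrarily little when $\theta$ is small and
$r_1$ is large. So we may assume that $e$ vanishes on some $[A,\infty)$ and satisfies
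\eqref{eq:slack}.

\emph{Step 2: the trial order parameter.} Put $\gamma(t)=\gamma_\beta(t)+\eps e'(t/\eps)$, with
$e'$ the right derivative. By \eqref{eq:slack} and Lemma~\ref{lem:eq}(c), this is an order
parameter for large $n$. Lemma~\ref{lem:response} gives $1-\chi(\eps r)=\eps^2(y(r)+o(1))$,
uniformly on $[0,A]$. By \eqref{eq:R0} and Lemma~\ref{lem:limits}(a),
\[
 \chi(\eps r)-R_{v_n}(\chi(\eps r))=\eps^4\bigl(y(r)^2-k_v(y(r))+o(1)\bigr).
\]
Apply Lemma~\ref{lem:upper} with $q=A\eps$, and use the other two estimates of
Lemma~\ref{lem:response}:
\[
 \liminf\frac{f_\beta-\cF_\beta(v_n)}{\eps^5}
 \ge\frac12\int_0^A\bigl(y^2-k_v(y)-e^2\bigr)\,dr=\frac12\int_0^Aj_\rho(r,y(r))\,dr .
\]
Let $A\to\infty$ and take the supremum over $y$.
\end{proof}

\section{Reduction to the spectrum}\label{sec:reduction}

This section proves Proposition~\ref{prop:reduction}. Constants may now depend on $\beta$. For a
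matrix-valued function $A$ of a symmetric matrix, put
\[
 \|A\|_p=\bigl(\E\tr\,(A(G)^*A(G))^{p/2}\bigr)^{1/p},\qquad
 \bar A(J)=\int_{O(N)}O^{\mathsf T}A(OJO^{\mathsf T})\,O\,dO .
\]
Let $G_t=tG+\sqrt{1-t^2}\,G'$, with $G'$ an independent copy of $G$, and let
$Q_tA(G)=\E[A(G_t)\mid G]$. Thus $Q_t=\sum_kt^k\Pi_k$, where $\Pi_k$ projects on the $k$th Wiener
chaos. Both $Q_t$ and $A\mapsto\bar A$ contract every norm $\|\cdot\|_p$. The second map is an
orthogonal projection for $\|\cdot\|_2$, and it commutes with every $\Pi_k$.

\subsection{A model with bounded derivatives}

Fix $\beta<\infty$ and a polynomial $\mathsf p(\lambda)=\sum_{k=0}^dc_k\lambda^k$, $d\ge1$. The
derivatives of $\sigma\cdot\mathsf p(G)\sigma$ in the entries of $G$ are unbounded, so we replace
the vectors $G^k\sigma$ by bounded variables. Fix $K,B,M\ge1$, and put
$\varrho(r)=KM^2\log\cosh(r/M)$. A state is $u=(u_0,\dots,u_d)$, with $u_0=\sigma\in\{-1,1\}^N$
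and $u_k\in[-B,B]^N$ for $k\ge1$. Put $\xi_k=u_k-Gu_{k-1}$. Let $\pi_G$ be the law of $u$ with
density proportional to
\begin{equation}\label{eq:bounded}
 \exp\Bigl(\frac\beta2\sum_{k=0}^dc_k\,\sigma\cdot u_k-\sum_{k=1}^d\sum_{i=1}^N\varrho(\xi_{k,i})\Bigr).
\end{equation}
Let $\Sigma(G)$ be the mean of $\sigma\sigma^{\mathsf T}$ under $\pi_G$, so that $\Sigma\succeq0$
and $\tr\Sigma=1$. Let $h(G)$ be the entropy of the law of $\sigma$ relative to the uniform law.
The model is unchanged when a signed permutation acts on all the $u_k$ and conjugates $G$.

\begin{lemma}[Approximation]\label{lem:approx}
For every $\eta>0$ there are $K,B,M$ such that
\[
 \liminf_{N\to\infty}\E\Bigl[\frac12\tr\bigl(\mathsf p(G)\Sigma(G)\bigr)-\frac{h(G)}{\beta N}\Bigr]
 \ge\lim_{N\to\infty}\E F_\beta(\mathsf p(G))-\eta .
\]
\end{lemma}

The proof is in Appendix~\ref{app}. In the next two lemmas $K,B,M$ are fixed. The first two steps
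of the next proof follow Chatterjee's method for disorder chaos \cite{Cha09}.

\begin{lemma}[Chaos]\label{lem:chaos}
There is $t_1>0$ with $\sup_N\|Q_{t_1}\Sigma\|_2<\infty$. For every $t\in(0,1)$ there is
$p\in(1,2)$ with $\sup_N\|Q_t\Sigma\|_p<\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: small correlation.} Given $u$, sample independent signs $w_{k,i}$ with means
$\tanh(\xi_{k,i}/M)$. The enlarged state $x=(u,w)$ consists of $2d+1$ vectors with entries in
$[-B,B]$. We still write $\pi_G$ for its law. The gradient in $G$ of its unnormalized
log-density is
\[
 \sum_{k=1}^d\Sym\Bigl[\bigl((KM+M^{-1})\tanh(\xi_k/M)-M^{-1}w_k\bigr)\,u_{k-1}^{\mathsf T}\Bigr].
\]
Hence $\nabla_G\log\pi_G(x)$ is a fixed linear combination of terms
$\E[\Sym(\tilde w_k\tilde u_{k-1}^{\mathsf T})\mid x,G]$. Here $\tilde x$ is either $x$, or $x$
with $w$ resampled, or an independent sample. In each case $\tilde x$ has law $\pi_G$.

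Given $(G,G_t)$, sample $x\sim\pi_G$ and $x'\sim\pi_{G_t}$ independently. Let
$Y(x,x')=N^{-1}\sum(a\cdot a')^2$, summed over the vectors $a$ of $x$ and $a'$ of $x'$. Put
$y_m(t)=\E Y^m$. Gaussian integration by parts gives
\[
 y_m'(t)=\frac2N\,\E\bigl[Y^m\,\nabla\log\pi_G(x)\cdot\nabla\log\pi_{G_t}(x')\bigr].
\]
The inner product of $\Sym(\tilde w_k\tilde u_{k-1}^{\mathsf T})$ with any of the corresponding
matrices for $\tilde x'$ is at most $NY(\tilde x,\tilde x')$ in absolute value. The pair
$(\tilde x,\tilde x')$ has the same law as $(x,x')$. So H\"older's inequality gives
$y_m'\le C_0y_{m+1}$, with $C_0$ independent of $m$ and $N$. It follows that
$\E e^{(\lambda-C_0t)Y}$ is nonincreasing in $t$ as long as $C_0t\le\lambda$.

At $t=0$ the two states are independent, and the law of $x$ is invariant under sign changes of
the sites. Hoeffding's and H\"older's inequalities give $\E e^{\lambda Y}\le2$ for a small
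$\lambda>0$. So there is $t_0\in(0,1)$ such that $a_m(t)=\E(\sigma\cdot\sigma'/N)^{2m}$
satisfies
\[
 a_m(t_0)\le(Cm/N)^m\qquad(m\ge1).
\]
Since $\|Q_t\Sigma\|_2^2=Na_1(t^2)$, the first claim holds with $t_1=\sqrt{t_0}$.

\emph{Step 2: every correlation.} Expand $\int\sigma^{\otimes2m}d\pi_G$ in Wiener chaos. This
shows that $a_m$ is a power series with nonnegative coefficients, and $a_m(1)\le1$. Given $t<1$,
choose $\theta\in(0,1)$ with $t^2\le t_0^\theta$. H\"older's inequality gives
$a_m(t^2)\le a_m(t_0)^\theta\le(Cm/N)^{\theta m}$.

\emph{Step 3: eigenvalues.} Let $\langle\cdot\rangle$ denote averages over independent samples
from $\E[\pi_{G_t}\mid G]$. Then $Q_t\Sigma=\langle\sigma\sigma^{\mathsf T}\rangle$, and
$b_m=\langle(\sigma\cdot\sigma'/N)^{2m}\rangle$ has mean $a_m(t^2)$. For a unit vector $e$,
\[
 \langle(e\cdot\sigma)^{2m}\rangle\le|\langle\sigma^{\otimes2m}\rangle|=N^mb_m^{1/2}.
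\]
Let $s_1\ge s_2\ge\dots$ be the eigenvalues of $Q_t\Sigma$, and let $E$ project on its first $m$
eigenvectors. The unit sphere of the range of $E$ has a $\frac12$-net with at most $5^m$ points.
So $\langle|E\sigma|^{2m}\rangle\le(20N)^mb_m^{1/2}$, and
$ms_m\le\langle|E\sigma|^2\rangle\le20Nb_m^{1/(2m)}$. By Step 2,
$\E s_m^2\le C(N/m)^{2-\theta}$. For $p=1+\theta/2$ we have $p(1-\theta/2)<1$, so
$N^{-1}\sum_m\E s_m^p$ is bounded.
\end{proof}

\subsection{Averaging over the orthogonal group}

\begin{lemma}[Isotropy]\label{lem:iso}
Let $T=T_N$ be matrix-valued functions with $\sup_N\|T\|_p<\infty$ for every $p<\infty$. For
every $t\in(0,1)$,
\[
 \E\tr\bigl[(T-\bar T)\,Q_t\Sigma\bigr]\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Put $\Sigma^\perp=\Sigma-\bar\Sigma$. The quantity in the statement equals
$\E\tr[T\,Q_t\Sigma^\perp]$.

\emph{Step 1: a fixed chaos.} Fix $k\ge0$. Let $\mathcal T$ be the tensor with $2k+2$ indices
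whose entry $(i,j,a_1,b_1,\dots,a_k,b_k)$ is the expected $k$th derivative of $\Sigma_{ij}$ in
the directions $\Sym(e_{a_l}e_{b_l}^{\mathsf T})$. It determines $\Pi_k\Sigma$ linearly and
$O(N)$-equivariantly, and
\[
 \|\Pi_k\Sigma\|_2^2=\frac{2^k}{k!\,N^{k+1}}\,|\mathcal T|^2 .
\]
Each entry of $G$ occurs in at most $2d$ terms of \eqref{eq:bounded}, with bounded coefficients,
and all derivatives of $\varrho$ are bounded. So the entries of $\mathcal T$ are bounded
uniformly in $N$.

The tensor $\mathcal T$ is invariant under signed permutations. So an entry depends only on the
partition of the $2k+2$ positions according to equal indices, and it vanishes if some block has
odd size. For each pairing of the positions, subtract from $\mathcal T$ the corresponding product
of Kronecker deltas, multiplied by the value of $\mathcal T$ on that pairing. The subtracted
tensor is $O(N)$-invariant. The remainder is bounded and is supported on tuples with at most $k$
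distinct indices. Its squared norm is therefore $O(N^k)$. Hence
$\|\Pi_k\Sigma^\perp\|_2^2\le C_k/N$. With the first part of Lemma~\ref{lem:chaos}, this gives
$\|Q_s\Sigma^\perp\|_2\to0$ for every $s<t_1$.

\emph{Step 2: analytic continuation.} Fix $t'\in(t,1)$, take the exponent $p$ of
Lemma~\ref{lem:chaos} for $t'$, and let $p'$ be its conjugate. The operator $Q_{e^{-z}}$
contracts $\|\cdot\|_2$ for $\operatorname{Re}z>0$, and it contracts
$\operatorname{ess\,sup}\|\cdot\|$ for real $z>0$. The norms $\|\cdot\|_p$ form a complex
interpolation scale. Apply Stein's interpolation theorem to the family $z=re^{i\vartheta\zeta}$,
$0\le\operatorname{Re}\zeta\le1$, $|\vartheta|<\pi/2$, as in \cite[Chapter~III]{Ste70}. It shows
that $Q_{e^{-z}}$ contracts $\|\cdot\|_{p'}$ in the sector $|\arg z|<\pi/p'$. So the analytic
functions
\[
 z\longmapsto\E\tr\bigl[(Q_{e^{-z}}T)(Q_{t'}\Sigma^\perp)\bigr]
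 =\E\tr\bigl[T\,Q_{t'e^{-z}}\Sigma^\perp\bigr]
\]
are bounded in that sector, uniformly in $N$. By Step 1 they tend to zero for large real $z$. By
Vitali's theorem they tend to zero in the whole sector. Take $e^{-z}=t/t'$.
\end{proof}

\begin{proposition}\label{prop:average}
Let $\beta\le\infty$, and let $\phi$ be Lipschitz. Let $T=T_N$ take symmetric values, with
$\sup_N\E\|T(G)\|^p<\infty$ for every $p$ and $\E\|\bar T(G)-\phi(G)\|\to0$. Then
\[
 \liminf_{N\to\infty}\E F_\beta(T(G))\ge\lim_{N\to\infty}\E F_\beta(\phi(G)).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:zero} we may take $\beta<\infty$. Given $\eta>0$, choose a polynomial $\mathsf p$
with $|\mathsf p-\phi|\le\eta$ on $[-3,3]$, and then $K,B,M$ as in Lemma~\ref{lem:approx}. In the
Gibbs variational principle for $T(G)$, use the law of $\sigma$ under $\E[\pi_{G_t}\mid G]$. By
convexity of the entropy,
\[
 \E F_\beta(T(G))\ge\frac12\E\tr[T\,Q_t\Sigma]-\frac{\E h(G)}{\beta N}.
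\]
By Lemma~\ref{lem:iso} we may replace $T$ by $\bar T$, with an error $o(1)$. Since $Q_t\Sigma$ is
positive and has normalized trace one, we may then replace $\bar T$ by $\mathsf p(G)$, with an
error at most $\eta+o(1)$. Finally,
\[
 \E\tr[\mathsf p(G)\,Q_t\Sigma]=\E\tr[\mathsf p(G_t)\Sigma(G)]
 \ge\E\tr[\mathsf p(G)\Sigma(G)]-C_{\mathsf p}\sqrt{1-t}.
\]
Apply Lemma~\ref{lem:approx}, and let $t\uparrow1$ and then $\eta\downarrow0$.
\end{proof}

\subsection{Proof of Proposition~\ref*{prop:reduction}}

Let $\mathcal K=\{J:F_\beta(J)\le f_\beta-\delta\}$, and let $\Prob$ also denote the law of $G$.
Let $L$ be the infimum in the proposition. It is finite, because the constant $v=2\delta$ is
admissible. We use twice that, for every law $\nu$ and event $A$,
\begin{equation}\label{eq:entropy}
 H(\nu\,|\,\Prob)\ge-\nu(A)\log\Prob(A)-\log2 .
\end{equation}
The empirical spectral law of $G$ satisfies a large deviation principle with speed $N^2$ and
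rate $\frac14\int\lambda^2d\mu-\frac12\iint\log|\lambda-\lambda'|\,d\mu\,d\mu$, up to an
additive constant \cite{BG97}. The semicircle law satisfies
$\int(2-x)v\,d\omega=-\iint v[x,x']\,d\omega\,d\omega$. So the rate at $\mu_v$ is
\begin{equation}\label{eq:BG}
 \frac14\int\bigl(v^2-2(2-x)v\bigr)\,d\omega-\frac12\iint\log\bigl(1+v[x,x']\bigr)\,d\omega\,d\omega=I(v).
\end{equation}

\emph{The lower bound on the probability.} Let $v$ be admissible, and put
$\tilde v=(1-\eta)v+\eta(1+v(0))\ge v+\eta$. Then
$\cF_\beta(\tilde v)\le f_\beta-\delta-\eta/2$. So the law $\nu$ of $\phi_{\tilde v}(G)$ has
$\nu(\mathcal K)\to1$. The slopes of $\phi_{\tilde v}$ lie in $[\eta,1]$. Changing variables in
the joint density of the eigenvalues, and using Wigner's theorem and \eqref{eq:BG}, we find
$N^{-2}H(\nu\,|\,\Prob)\to I(\tilde v)$. Apply \eqref{eq:entropy} and let $\eta\downarrow0$,
using the convexity of $I$. This gives
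\begin{equation}\label{eq:easy}
 \limsup_{N\to\infty}\bigl(-N^{-2}\log\Prob(\mathcal K)\bigr)\le L .
\end{equation}

\emph{Transport.} Now let $\nu=\Prob(\,\cdot\mid\mathcal K)$, so that
$H(\nu\,|\,\Prob)=-\log\Prob(\mathcal K)$. The set $\mathcal K$ is convex. By Caffarelli's
contraction theorem \cite{Caf00}, $\nu$ is the law of $T(G)$, where $T$ is the gradient of a
convex function and is $1$-Lipschitz for the Frobenius norm. The law $\nu$ is invariant under
signed permutations, so $\E T(G)=a\,\mathrm{Id}$ for some $a\in\R$. Shifting the mean this far
costs entropy at least $N^2a^2/4$, so $a$ is bounded by \eqref{eq:easy}. Gaussian concentration
for $e\cdot T(G)e$, with $e$ in a net of the unit sphere, then bounds all moments of $\|T(G)\|$.

The map $\bar T$ is also a $1$-Lipschitz gradient of a convex function. Let $\bar\nu$ be the law
of $\bar T(G)$. The Monge--Amp\`ere equation \cite{McC97} gives
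\[
 H(\nu\,|\,\Prob)=\E\Bigl[\frac N4\Tr\bigl(T(G)^2-G^2\bigr)-\log\det\nabla T(G)\Bigr].
\]
By concavity of $\log\det$, we have $\E\log\det\nabla\bar T\ge\E\log\det\nabla T>-\infty$. So
the same formula holds for $\bar\nu$ and $\bar T$, and
\begin{equation}\label{eq:gain}
 H(\nu\,|\,\Prob)\ge H(\bar\nu\,|\,\Prob)+\frac{N^2}4\|T-\bar T\|_2^2 .
\end{equation}

\emph{The averaged map is spectral.} By equivariance, $\bar T$ maps a diagonal matrix with
entries $\lambda_i$ to a diagonal matrix, with entries $t_i$ say. Exchange $\lambda_i$ and
$\lambda_j$, and use that $\bar T$ is monotone and $1$-Lipschitz. This gives
$0\le t_i-t_j\le\lambda_i-\lambda_j$ whenever $\lambda_i\ge\lambda_j$. The ordered eigenvalues
$\lambda_i$ of $G$ and $t_i$ of $\bar T(G)$ are $1$-Lipschitz functions of $G$. So their largest
deviation from their means has expectation $O(\sqrt{\log N/N})$. Interpolate linearly between the
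points $(\E\lambda_i,\E t_i)$, and extend by constants. Every subsequence has a further
subsequence along which these functions converge uniformly to a nondecreasing $1$-Lipschitz
function $\phi$. Then $\E\|\bar T(G)-\phi(G)\|\to0$.

\emph{Conclusion.} Put $v(x)=2-x-\phi(2-x)$ on $[0,4]$. It is nonincreasing and $1$-Lipschitz.
We do not yet know its sign, but $I(v)$, $\cF_\beta(v)$ and \eqref{eq:BG} do not require one.
Since $T(G)\in\mathcal K$, Proposition~\ref{prop:average} gives
$\cF_\beta(v)\le f_\beta-\delta$. Under $\bar\nu$ the empirical spectral law converges to
$\mu_v$. Apply \eqref{eq:entropy} to small neighbourhoods of $\mu_v$. The large deviation upper
bound and \eqref{eq:BG} give $\liminf N^{-2}H(\bar\nu\,|\,\Prob)\ge I(v)$. The positive part
$v_+$ is admissible, and $I(v)\ge I(v_+)\ge L$. The first of these inequalities is strict unless
$v=v_+$.

Compare with \eqref{eq:easy} and \eqref{eq:gain}. All the inequalities must be equalities in the
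limit. So $-N^{-2}\log\Prob(\mathcal K)\to L$, the function $v$ belongs to $\cW$ and is a
minimizer, and $\|T-\bar T\|_2\to0$. The minimizer is unique by strict convexity. By the
Hoffman--Wielandt inequality, the empirical spectral law under $\nu$ converges to $\mu_v$. \qed

\section{Earlier work and open questions}\label{sec:disc}

\subsection{Earlier work}

The exponent $12/5$ and the dependence on $\rho_\beta$ are the prediction of Parisi and Rizzo
\cite{PR10}. For the spherical two-spin model at zero temperature, the question reduces to
pushing down the largest eigenvalue, and the exponent is $3$ \cite{DM06}. Huang and Sellke
\cite{HS23} obtained the speed $N^2$ for general spherical models from a large family of nearly
orthogonal near-maximizers. Lemma~\ref{lem:chaos} plays a similar role here. For Ising spins,
variance bounds give lower-tail bounds through the inequality of Paouris and Valettas
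\cite{PV18}. With the variance of order $N^{1/3}$ found in \cite{OAI26b}, that route reaches the
speed $N^{5/3}$ at positive temperature.

The control problem in Lemma~\ref{lem:lower} is that of Auffinger and Chen \cite{AC15b}. Using a
martingale as the control is in the spirit of Mourrat's un-inverted formula \cite{Mou25}. The
quadratic form of Lemma~\ref{lem:response} is consistent with the upper tail. If
$\gamma(t)=\rho t$ is replaced by the constant $\theta$ on $[0,3\theta/(2\rho))$, then
$\frac12\int(D-D_*)^2=\frac9{640}\rho^{-3}\theta^5$. This is the fifth-order law of Pei
\cite{Pei26}, which was the starting point of this work.

\subsection{Inputs and open questions}\label{sec:open}

Four inputs come from unrefereed preprints: the pressure formula \eqref{eq:formula}
\cite{OAI26a}, the concavity of $\ell$ \cite{CIM26,OAI26a}, the interval support of the Parisi
measure \cite{Lop26}, and the uniform lower bound on $\rho_\beta$ \cite{AL26}. A Lean
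formalization accompanies the first.

We let $N\to\infty$ before $\delta\downarrow0$, and our errors carry no rate. Parisi and Rizzo
also conjecture that \eqref{eq:law} describes the lower tail of the fluctuations on the scale
$N^{-5/6}$, whose limit law is constructed in \cite{OAI26b}. We do not prove this. It would
need quantitative forms of \eqref{eq:formula} and Lemma~\ref{lem:iso}. They expect the same
constant for other models with full replica symmetry breaking, which we do not treat. We also
do not know whether $a_*$ has a closed form.

\appendix
\section{Proof of Lemma~\ref*{lem:approx}}\label{app}

Write $A(u)=\frac\beta2\sum_kc_k\,\sigma\cdot u_k$ and $F=\lim\E F_\beta(\mathsf p(G))$. Let
$\lambda_G$ be the law of $u$ on $\{-1,1\}^N\times\R^{dN}$ under which $\sigma$ is uniform and
the $\xi_{k,i}$ are independent, with density proportional to $e^{-\varrho}$. Then $\pi_G$ is
proportional to $e^A\lambda_G$ restricted to the box $[-B,B]^{dN}$. Call its normalizing constant
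$Z(G)$. Since $u_k=G^k\sigma+\sum_{j\le k}G^{k-j}\xi_j$,
\begin{equation}\label{eq:A}
 \Bigl|A(u)-\frac\beta2\,\sigma\cdot\mathsf p(G)\sigma\Bigr|\le C(1+\|G\|)^d\sqrt N\,|\xi| .
\end{equation}
Constants without subscripts depend only on $\mathsf p$ and $\beta$.

\paragraph{Step 1: the box costs little.}
We show that, for each $K$, there is $B$ such that for all large $M$,
\begin{equation}\label{eq:Z}
 \liminf_{N\to\infty}N^{-1}\E\log Z\ge\beta F-CK^{-1/2}.
\end{equation}
We have $\varrho(r)\le Kr^2/2$, and $\int e^{-\varrho}\to\sqrt{2\pi/K}$ as $M\to\infty$. So it
suffices to treat $\varrho(r)=Kr^2/2$. If $\|G\|\le3$ and $|\xi|^2\le2dN/K$, then
$\sum_{k\ge1}|u_k|^2\le B_0N$, with $B_0$ depending only on $d$. Let $Z'(G)$ be the integral of
$e^A\lambda_G$ over this ball. Let $Z''(G)\le Z(G)$ be the integral over the intersection of the
ball with the box. By \eqref{eq:A} and Markov's inequality for $|\xi|^2$, with probability
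tending to one we have $\|G\|\le3$ and $N^{-1}\log Z'\ge\beta F-CK^{-1/2}$.

Fix a small $\kappa>0$, and put $n=\lceil\kappa N\rceil$ and $B=2\sqrt{dB_0/\kappa}$. Choose a
uniformly random set $\mathcal S$ of $n$ sites, and let $O$ be a Haar orthogonal transformation
of the coordinates in $\mathcal S$. We claim that, for every $u$ in the ball and large $N$,
\begin{equation}\label{eq:rotate}
 \Prob_O\bigl((Ou_1,\dots,Ou_d)\in[-B,B]^{dN}\bigr)\ge e^{-C\sqrt\kappa N}.
\end{equation}
Fewer than $n$ rows of the matrix $(u_1,\dots,u_d)$ have norm above $\sqrt{B_0/\kappa}$. The set
$\mathcal S$ contains all of them with probability at least $1/\binom Nn$. After the
transformation, the rows in $\mathcal S$ have the law of $X(X^{\mathsf T}X)^{-1/2}E$. Here $X$ is
an $n\times d$ standard Gaussian matrix and $E$ is a fixed $d\times d$ matrix with
$\|E\|\le\sqrt{B_0N}$. A standard Gaussian conditioned on $[-1,1]$ has variance larger than
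$\frac14$. So, with probability at least $e^{-Cn}$, all entries of $X$ lie in $[-1,1]$ and
$X^{\mathsf T}X\succeq\frac n4\,\mathrm{Id}$. On this event every row has norm at most $B$. This
proves \eqref{eq:rotate}.

Replacing $(G,u_1,\dots,u_d)$ by $(OGO^{\mathsf T},Ou_1,\dots,Ou_d)$ has the same effect on the
exponent as replacing $\sigma$ by $O^{\mathsf T}\sigma$. Since
$|O^{\mathsf T}\sigma-\sigma|\le2\sqrt n$, the exponent changes by at most $C_K\sqrt\kappa N$ on
the ball when $\|G\|\le3$. Hence
\[
 Z''(OGO^{\mathsf T})\ge e^{-C_K\sqrt\kappa N}\,\vartheta\,Z'(G),
\]
where $\vartheta\in[0,1]$ is the fraction of $Z'(G)$ carried by the states that $O$ moves into
the box. By \eqref{eq:rotate}, $\vartheta\ge\frac12e^{-C\sqrt\kappa N}$ with probability at least
$\frac12e^{-C\sqrt\kappa N}$ over $O$. The matrix $OGO^{\mathsf T}$ has the law of $G$. So the
event
\[
 \|G\|\le3,\qquad N^{-1}\log Z''(G)\ge\beta F-CK^{-1/2}-C_K\sqrt\kappa
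\]
has probability at least $\frac14e^{-C\sqrt\kappa N}$. By Gaussian concentration, with
probability tending to one, $G$ is within Frobenius distance $C\kappa^{1/4}$ of this event. On
$\{\|G\|\le3\}$ the function $N^{-1}\log Z''$ is $C_K$-Lipschitz for the operator norm, with
$C_K$ independent of $B$. Taking $\kappa$ small gives \eqref{eq:Z} in probability. It holds in
mean because $|N^{-1}\log Z|\le C_{K,B}(1+\|G\|^2)$.

\paragraph{Step 2: a fourth moment.}
Write $\langle\cdot\rangle$ for the mean under $\pi_G$. We show that
\begin{equation}\label{eq:fourth}
 \E\langle\xi_{k,i}^4\rangle\le C_{K,B},\qquad\text{uniformly in $M$ and $N$.}
\end{equation}
By symmetry we may take $i=1$. Let $g$ be the first row of $G$. Let $G^-$ be $G$ with its first
row and column set to zero, and let $\langle\cdot\rangle_-$ refer to $\pi_{G^-}$. Put
$X=\sum_k|g\cdot u_{k-1}|$, so that $|\xi_{k,1}|\le B+X$. Since $0\le\varrho''\le K$, the
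exponents in \eqref{eq:bounded} at $G$ and at $G^-$ differ by $l-r$, where
\[
 l=\sum_k\varrho'(u_k-G^-u_{k-1})\cdot(G-G^-)u_{k-1},\qquad 0\le r\le C_{K,B}\,(|g|^2+X^2).
\]
We have $|\varrho'(s)|\le K|s|$. So, for fixed $G^-$ and $u$, the variables $l$ and
$g\cdot u_{k-1}$ are centered Gaussians with variance at most $C_{K,B}(1+\|G^-\|^2)$. The
function $(3+\log z)^4$ is concave on $[1,\infty)$. Jensen's inequality therefore gives
\[
 \langle X^4\rangle\le\bigl(3+\log\langle e^X\rangle\bigr)^4,\qquad
 \log\langle e^X\rangle\le\log\langle e^{X+|l|}\rangle_-+\langle r+|l|\rangle_- .
\]
The last term has a bounded fourth moment. For the one before it, the same concavity gives
\[
 \E_g\bigl(3+\log\langle e^{X+|l|}\rangle_-\bigr)^4
 \le\bigl(3+\log\langle\E_ge^{X+|l|}\rangle_-\bigr)^4\le C_{K,B}(1+\|G^-\|^2)^4 .
\]
This proves \eqref{eq:fourth}.

\paragraph{Step 3: conclusion.}
Put $a^2=N^{-1}\E\langle|\xi|^2\rangle$. We have
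$H(\pi_G\,|\,\lambda_G)=\langle A\rangle-\log Z$. By \eqref{eq:A} and \eqref{eq:Z}, its
expectation is at most $CN(1+a)$ for large $N$. By convexity $\varrho(s)/2\ge\varrho(s/2)$, so
$\int e^{-\varrho/2}\le2\int e^{-\varrho}$. The entropy inequality then gives
\[
 \frac12\Bigl\langle\sum_{k,i}\varrho(\xi_{k,i})\Bigr\rangle\le H(\pi_G\,|\,\lambda_G)+dN\log2 .
\]
Also $Ks^2/2\le\varrho(s)+Ks^4/(12M^2)$. For large $M$, \eqref{eq:fourth} therefore yields
$Ka^2\le C(1+a)$, that is, $a\le CK^{-1/2}$. Finally $h(G)\le H(\pi_G\,|\,\lambda_G)$, so
\eqref{eq:A} gives
\[
 \E\Bigl[\frac\beta2\tr\bigl(\mathsf p(G)\Sigma(G)\bigr)-\frac{h(G)}N\Bigr]
 \ge\frac1N\E\log Z-Ca\ge\beta F-CK^{-1/2}-o(1).
\]
Take $K$ large. \qed

\begin{thebibliography}{CGKLM}
\small
\bibitem[AC15a]{AC15a} A.~Auffinger and W.-K.~Chen, On properties of Parisi measures,
\emph{Probab. Theory Related Fields} 161 (2015).
\bibitem[AC15b]{AC15b} A.~Auffinger and W.-K.~Chen, The Parisi formula has a unique minimizer,
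\emph{Comm. Math. Phys.} 335 (2015).
\bibitem[AL26]{AL26} P.~M.~Aronow and P.~Lopatto, Quantitative Parisi formulas and fluctuations
in the Sherrington--Kirkpatrick model, arXiv:2609.09103.
\bibitem[BG97]{BG97} G.~Ben Arous and A.~Guionnet, Large deviations for Wigner's law and
Voiculescu's non-commutative entropy, \emph{Probab. Theory Related Fields} 108 (1997).
\bibitem[Caf00]{Caf00} L.~A.~Caffarelli, Monotonicity properties of optimal transportation and
the FKG and related inequalities, \emph{Comm. Math. Phys.} 214 (2000).
\bibitem[CGKLM]{CGKLM} H.-B.~Chen, A.~Guionnet, J.~Ko, B.~Lacroix-A-Chez-Toine and
J.-C.~Mourrat, One-sided large deviations for the ground-state energy of spin glasses,
arXiv:2603.06368.
\bibitem[Cha09]{Cha09} S.~Chatterjee, Disorder chaos and multiple valleys in spin glasses,
arXiv:0907.3381.
\bibitem[Che17]{Che17} W.-K.~Chen, Variational representations for the Parisi functional and the
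two-dimensional Guerra--Talagrand bound, \emph{Ann. Probab.} 45 (2017).
\bibitem[Che23]{Che23} W.-K.~Chen, A Gaussian convexity for logarithmic moment generating
functions with applications in spin glasses, arXiv:2311.08351.
\bibitem[CIM26]{CIM26} H.-B.~Chen, V.~Issa and J.-C.~Mourrat, Free energy of non-convex
multi-species spin glasses with centered Ising spins, arXiv:2606.16636.
\bibitem[DFM94]{DFM94} V.~Dotsenko, S.~Franz and M.~M\'ezard, Partial annealing and
overfrustration in disordered systems, \emph{J. Phys. A} 27 (1994).
\bibitem[DM06]{DM06} D.~S.~Dean and S.~N.~Majumdar, Large deviations of extreme eigenvalues of
random matrices, \emph{Phys. Rev. Lett.} 97 (2006).
\bibitem[HS23]{HS23} B.~Huang and M.~Sellke, A constructive proof of the spherical Parisi
formula, arXiv:2311.15495.
\bibitem[Lop26]{Lop26} P.~Lopatto, Full replica symmetry breaking in the
Sherrington--Kirkpatrick model, arXiv:2607.11756.
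\bibitem[McC97]{McC97} R.~J.~McCann, A convexity principle for interacting gases,
\emph{Adv. Math.} 128 (1997).
\bibitem[Mou25]{Mou25} J.-C.~Mourrat, Un-inverting the Parisi formula,
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} (2025).
\bibitem[OAI26a]{OAI26a} OpenAI, All-temperature pressure for orthogonally invariant Ising spin
glasses, preprint, 25 September 2026, \url{https://github.com/openai/math}.
\bibitem[OAI26b]{OAI26b} OpenAI, The low-temperature Sherrington--Kirkpatrick free-energy
limiting law, preprint, 24 September 2026, \url{https://github.com/openai/math}.
\bibitem[Pei26]{Pei26} Y.~R.~Pei, Upper deviations of the Sherrington--Kirkpatrick free energy:
the fifth-order law and the onset of constrained Parisi measures, arXiv:2610.06480.
\bibitem[PR10]{PR10} G.~Parisi and T.~Rizzo, Universality and deviations in disordered systems,
\emph{Phys. Rev. B} 81 (2010); arXiv:0901.1100.
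\bibitem[PV18]{PV18} G.~Paouris and P.~Valettas, A Gaussian small deviation inequality for
convex functions, \emph{Ann. Probab.} 46 (2018).
\bibitem[Ste70]{Ste70} E.~M.~Stein, \emph{Topics in Harmonic Analysis Related to the
Littlewood--Paley Theory}, Princeton University Press, 1970.
\bibitem[Tal06]{Tal06} M.~Talagrand, The Parisi formula, \emph{Ann. of Math.} 163 (2006).
\bibitem[Tal07]{Tal07} M.~Talagrand, Large deviations, Guerra's and A.S.S. schemes, and the
Parisi hypothesis, \emph{J. Stat. Phys.} 126 (2007).
\end{thebibliography}

\end{document}
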